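\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,geometry}
\title{The optimal exponent in the weak Harnack inequality\\ for large ellipticity ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pu}{\mathcal{M}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{Sym}_{\ff}}
\newcommand{\mdet}{{\det}_{\ff}}
\begin{document}
\maketitle

\textbf{Abstract:} We determine how the exponent in the Krylov--Safonov weak Harnack inequality depends on a large ellipticity ratio $K$. In $\rr^n$, $n\geq 3$, the optimal exponent is $(1+o(1))\,n(n-1)^nK^{1-n}$, far below the value of order $K^{-1}$ suggested by the fundamental solution. The same formula holds for Hermitian coefficients in $\cc^n$ and hyperhermitian coefficients in $\hh^n$. We also find the asymptotics of the best constant in the growth lemma.

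\section{Introduction}

The regularity theory of elliptic equations in nondivergence form rests on the following result of Krylov and Safonov \cite{KS80}, cf. also \cite{T80, CC95}.

\begin{theorem*}
Let $a$ be a field of symmetric matrices on $B_6\subset\rr^n$ with $I\leq a\leq KI$. There are $p>0$ and $C$, depending only on $n$ and $K$, such that every non negative $u\in C^2(B_6)$ with $\tr(aD^2u)\leq 0$ satisfies
\begin{equation}\label{wh}
\Big(\int_{B_1}u^p\Big)^{1/p}\leq C\inf_{B_1}u .
\end{equation}
\end{theorem*}

Let $p(K)$ be the supremum of the admissible exponents. It is the local integrability exponent of supersolutions. For equations in divergence form the corresponding number is $n/(n-2)$, whatever the ellipticity. Here it tends to zero as $K\to\infty$, and the question is how fast.

Let us review what is known. The fundamental solution $|x|^{1-(n-1)K}$ shows that $p(K)\leq n/((n-1)K-1)$. Lower bounds have mostly been studied together with Lin's $W^{2,\varepsilon}$ estimate \cite{Lin86}. Le \cite{Le20} obtained an exponent polynomial in $1/K$, and Mooney \cite{M19}, working with convex envelopes, reached the order $K^{1-n}$. Examples and refinements for the $W^{2,\varepsilon}$ problem are due to Armstrong, Silvestre and Smart \cite{ASS12} and to Nascimento and Teixeira \cite{NT23, NT26}, the last paper containing the sharp planar threshold. Examples for that problem only need large second derivatives and may well be bounded functions, so they do not restrict $p(K)$. The companion question about the exponent in the Aleksandrov maximum principle, Pucci's conjecture, was recently settled by Chen, Trudinger and Wang \cite{CTW26} and by Hung and Wu \cite{HW26}. For the weak Harnack inequality the two orders $K^{1-n}$ and $K^{-1}$ agree in the plane. For $n\geq3$ even the correct power of $K$ was, as far as we know, an open problem.

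In pluripotential theory the fundamental solution sometimes predicts the integrability exponent and sometimes does not. It does for $m$-subharmonic functions, by the recent proof of B\l ocki's conjecture \cite{Opt26}. It does not for quaternionic plurisubharmonic functions, as Sroka showed in \cite{S20}.

We prove that it fails to do so for \eqref{wh}, and we find the true rate. Put
$$\varepsilon_K=n(n-1)^nK^{1-n}.$$
For $n\geq3$, $\eta>0$ and $K\geq K_0(n,\eta)$ we show that, for all $\tau\geq1$,
$$(1-\eta)\,\tau^{-(1+\eta)\varepsilon_K}\;\leq\;\sup_u\frac{|\{u>\tau\}\cap B_1|}{|B_1|}\;\leq\;(1+\eta)\,\tau^{-(1-\eta)\varepsilon_K},$$
where $u$ runs over non negative supersolutions with $\inf_{B_1}u\leq1$. In particular $p(K)/\varepsilon_K\to1$. The result holds with the same $\varepsilon_K$ for Hermitian coefficients in $\cc^n$ and hyperhermitian ones in $\hn[]{}$\unskip, where the real theory would only give the orders $K^{1-2n}$ and $K^{1-4n}$.

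The estimate from above is proved in Section 3. In the complex and quaternionic cases of an auxiliary lemma we use the device by which Sroka \cite{S20}, following Dinew and Ko\l odziej \cite{DK14}, compared volume and quaternionic capacity. One tests only with functions from a much smaller cone, and a pointwise determinant inequality passes information from the Monge--Amp\`ere operator of that cone to the operator under study. It appears in Lemma \ref{meas}, where the test function solves a Monge--Amp\`ere equation. The main step is a similar comparison in Theorem \ref{upper}, where the test functions are envelopes. The use of envelopes with increasing opening is taken from \cite{M19}. Averaging over the opening produces the constant $n(n-1)^n$.

In Section 4 we show that the smaller cone loses nothing, not even in the constant. The construction combines two known tools: iterated radial bumps, as in \cite{ASS12}, and staircase laminates, cf. \cite{MS03, F03, CFM05}. Neither is enough alone. A bump increases the values of $u$ by a factor $e^{cK}$, but leaves a fixed part of the volume unfit for the next bump. A laminate wastes very little volume, but oscillates too fast to increase the values. The new point is that a laminate can repair the region spoiled by a bump, up to a fraction of order $K^{2-n}$, at a cost in scale of only $e^{o(K)}$.

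Our results are asymptotic in $K$. We do not compute $p(K)$ for a fixed $K$, and we do not claim optimality of the resulting H\"older exponent for solutions.

\section{Preliminaries}

Let $\ff$ be $\rr$, $\cc$ or $\hh$, let $d=\dim_\rr\ff$, and identify the right module $\ff^n$ with $\rr^N$, $N=dn$. Throughout $n\geq3$. The letters $c,C$ denote positive constants which may depend on $n$ and on the parameters fixed in a given proof, but never on $K$ or $u$.

Let $\sym$ be the space of real symmetric $N\times N$ matrices commuting with multiplication by scalars from $\ff$. Every $A\in\sym$ can be written as
$$A=\sum_{i=1}^n\lambda_iP_{e_i},\qquad \lambda_1\leq\dots\leq\lambda_n,$$
where $(e_i)$ is an orthonormal basis over $\ff$ and $P_\xi$ is the orthogonal projection onto the line $\xi\ff$. We call the $\lambda_i$ the eigenvalues of $A$ and put $\mdet A=\lambda_1\cdots\lambda_n$. For $\ff=\hh$ this is the Moore determinant.

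For a real symmetric matrix $S$ let $S_\ff$ be its average under conjugation by the unit scalars. The map $S\mapsto S_\ff$ is the orthogonal projection onto $\sym$. It preserves inequalities, and $(\xi\otimes\xi)_\ff=P_\xi/d$ for $|\xi|=1$. We write
$$Hu=(D^2u)_\ff .$$
Up to normalization this is the real, complex or quaternionic Hessian, cf. \cite{A03, AV06}. With $r=|x|$ and $\nu=x/r$ we have
\begin{equation}\label{rad}
H\big(f(|x|)\big)=\frac{f'}{r}\,I+\frac1d\Big(f''-\frac{f'}{r}\Big)P_\nu .
\end{equation}
By $\pp$ we denote the cone of convex, plurisubharmonic or quaternionic plurisubharmonic functions respectively. Its elements are subharmonic, and a $C^{1,1}$ function $v$ belongs to it exactly when $Hv\geq0$ almost everywhere.

For $K\geq1$ and $A\in\sym$ put
$$\pu(A)=\sum_i\lambda_i^+-K\sum_i\lambda_i^-=\frac1d\min\{\tr(aA)\;|\;a\in\sym,\ I\leq a\leq KI\}.$$
The function $\pu$ is increasing and positively homogeneous.

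\begin{definition*}
A function $u$ of class $C^2$ is a supersolution if $\pu(Hu)\leq0$. Equivalently, $\tr(aD^2u)\leq0$ for some field $a$ with values in $\sym$ such that $I\leq a\leq KI$. We denote by $\mathcal S_K$ the set of non negative supersolutions in $B_6$ with $\inf_{B_1}u\leq1$.
\end{definition*}

We use the following facts about the Dirichlet problem in the unit ball. Solvability is due to \cite{CNS84, CKNS85}. The first estimate is Aleksandrov's and the second is Ko\l odziej's \cite{K96, K98}. Here $\det$ is the determinant of a real $N\times N$ matrix.

\begin{theorem*}
Let $f$ be smooth and positive on $\overline{B_1}\subset\rr^N$.

(i) There is a convex $v\in C^\infty(\overline{B_1})$, vanishing on $\partial B_1$, with $\det D^2v=f$. It satisfies $\|v\|_\infty\leq C\|f\|_{L^1}^{1/N}$.

(ii) If $\rr^N=\cc^{N/2}$, there is a plurisubharmonic $v\in C^\infty(\overline{B_1})$, vanishing on $\partial B_1$, with $\det (D^2v)_\cc=f^2$. It satisfies $\|v\|_\infty\leq C_q\|f\|_{L^q}^{2/N}$ for every $q>1$.
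\end{theorem*}

We also need the Chern--Levine--Nirenberg inequality in the following form. If $v_1,v_2\in\pp\cap C^{1,1}(B_{3/2})$ and $\zeta\in C_c^\infty(B_{3/2})$, then
\begin{equation}\label{cln}
\Big|\int\zeta\,(\mdet Hv_1-\mdet Hv_2)\Big|\leq C_\zeta\,\|v_1-v_2\|_\infty\big(\|v_1\|_\infty+\|v_2\|_\infty\big)^{n-1}.
\end{equation}
To obtain it, write the difference of determinants as a sum of mixed determinants containing $H(v_1-v_2)$, move $H$ onto $\zeta$ by integration by parts, and apply the usual bound for mixed Monge--Amp\`ere masses. For these operations see \cite{BT76} in the complex case and \cite{A03} in the quaternionic one. The real case follows from the complex one on a tube domain.

The properties of envelopes listed next are standard. We include the proof in order to cover the three cases at once.

\begin{proposition}\label{env}
Let $\psi\in C^2_c(B_4)$ be non negative. For $t>0$ put
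$$\varphi_t=\sup\{g\;|\;g\leq\psi\text{ in }\rr^N,\ g+t|x|^2/2\in\pp\}.$$
Then $\varphi_t\in C^{1,1}(\rr^N)$ increases with $t$, $0\leq\varphi_t\leq8t$, and $H\varphi_t\geq-tI$ almost everywhere. Moreover $H\varphi_t=H\psi$ almost everywhere on $\{\varphi_t=\psi\}$, and $\mdet(tI+H\varphi_t)=0$ almost everywhere on $\{\varphi_t<\psi\}$.
\end{proposition}

\begin{proof}
The upper semicontinuous regularization of $\varphi_t$ is a competitor, hence so is $\varphi_t$. Monotonicity in $t$ is clear. Zero is a competitor, so $\varphi_t\geq0$ and $\varphi_t=0$ outside $B_4$. The maximum principle for the subharmonic function $\varphi_t+t|x|^2/2$ gives $\varphi_t\leq8t$.

If $D^2\psi\leq C_\psi I$, then for every $z$ the function $\frac12\big(\varphi_t(x+z)+\varphi_t(x-z)-C_\psi|z|^2\big)$ is a competitor. Thus $D^2\varphi_t\leq C_\psi I$. Together with $\Delta\varphi_t\geq-Nt$ this gives $\varphi_t\in C^{1,1}$. Second derivatives of two $C^{1,1}$ functions agree almost everywhere on the set where the functions agree.

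Finally, suppose that $\varphi_t$ is twice differentiable at $x_0$, that $\varphi_t(x_0)<\psi(x_0)$, and that $tI+H\varphi_t(x_0)>0$. Let $q$ be the Taylor polynomial of second order at $x_0$. For small $s>0$, and then small $\rho>0$, replace $\varphi_t$ in $B_\rho(x_0)$ by $\max\{\varphi_t,\;q-s|x-x_0|^2+s\rho^2/2\}$. This is a competitor which is larger at $x_0$, a contradiction.
\end{proof}

\section{Local integrability of supersolutions}

We first show that the envelopes of a supersolution are much smaller than their opening. This will allow us to localize with the help of \eqref{cln}. Put
$$\gamma=NK,\qquad\sigma=\frac1{\gamma+1}.$$

\begin{lemma}\label{net}
If $u\in\mathcal S_K$, $x\in B_2$ and $0<\rho<1$, then $\min_{\overline{B_\rho(x)}}u\leq(12/\rho)^\gamma$.
\end{lemma}

\begin{proof}
Denote the minimum by $s$ and suppose $s>1$. Let $w(z)=s\rho^\gamma(|z-x|^{-\gamma}-4^{-\gamma})$. By \eqref{rad} the eigenvalues of $Hw$ are a positive multiple of $(-1,\dots,-1,(\gamma+2)/d-1)$, so $\pu(Hw)>0$. Hence $u-w$ has no local minimum in the annulus $\rho<|z-x|<4$. It is non negative on the boundary, so $u\geq w$ in the annulus. At a point of $\overline{B_1}$ where $u\leq1$ we get
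$$1\geq s\rho^\gamma(3^{-\gamma}-4^{-\gamma})\geq \tfrac13\,s\,(\rho/4)^\gamma .\qedhere$$
\end{proof}

The next lemma is proved in the same way as the comparison of volume and capacity in \cite{DK14, S20}.

\begin{lemma}\label{meas}
Let $\kappa=n-1$ if $\ff=\rr$, and let $\kappa>d(n-1)/2$ otherwise. If $u\geq0$ is a supersolution near $\overline{B_\rho(z)}$ and $u(z)\leq s$, where $s>0$, then
$$|\{u\leq2s\}\cap B_\rho(z)|\geq c_\kappa K^{-\kappa}|B_\rho| .$$
\end{lemma}

\begin{proof}
We may assume $z=0$ and $\rho=s=1$. The compact set $E=\{u\leq2\}\cap\overline{B_1}$ has positive measure. Put $q=1$ if $\ff=\rr$ and $q=2\kappa/(d(n-1))>1$ otherwise. Choose a smooth positive $f$ with $f\geq1$ on $E$ and $\int_{B_1}f^q\leq2|E|$.

For $\ff=\rr$ let $v$ be the solution from (i). For $\ff=\cc$ and for $\ff=\hh$ let $v$ be the solution from (ii), the complex structure being multiplication by $i$. In both cases $v\leq0$ and
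$$\|v\|_\infty\leq C|E|^{(n-1)/(n\kappa)}.$$

Let $a\in\sym$ with $I\leq a\leq KI$, and let $\lambda$ be its largest eigenvalue. Then $\det a\geq\lambda^d$, so
$$\tr a\leq N\lambda\leq NK^{1-1/n}(\det a)^{1/N}.$$
If $\ff\neq\rr$, then $a$ commutes with the complex structure and $\tr(aD^2v)=\tr(a(D^2v)_\cc)$. In all cases the inequality between arithmetic and geometric means gives
$$\tr(aD^2v)\geq N(\det a)^{1/N}\geq K^{-(1-1/n)}\tr a\qquad\text{on }E.$$

The function $w=u+2(|x|^2-1)-5K^{1-1/n}v$ is non negative on $\partial B_1$. A negative minimum of $w$ would be attained at an interior point belonging to $E$. With $a$ such that $\tr(aD^2u)\leq 0$ at that point, we would have $0\leq\tr(aD^2w)\leq4\tr a-5\tr a$, which is absurd. Thus $w(0)\geq0$, that is $5K^{1-1/n}|v(0)|\geq1$. The bound for $\|v\|_\infty$ now gives the claim.
\end{proof}

\begin{remark}
For $\ff=\cc,\hh$ the power $d(n-1)/2$ cannot be lowered. Indeed, writing $x=(x_1,x')\in\ff\times\ff^{n-1}$, the function $1-|x_1|^2+K|x'|^2/(n-1)$ is a supersolution which exceeds $2$ outside a tube of width $CK^{-1/2}$. In what follows we only use the lemma with some $\kappa\leq N$.
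\end{remark}

For the rest of the section we fix $u\in\mathcal S_K$. We take $\psi=\chi u$, where $\chi\in C_c^\infty(B_4)$ is non negative and equal to one on $B_3$. Let $\varphi_t$ be the envelopes from Proposition \ref{env}.

\begin{lemma}\label{small}
For $t\geq1$ we have $\varphi_t\leq CK^Nt^{1-\sigma}$ in $B_{3/2}$.
\end{lemma}

\begin{proof}
Put $\rho=12t^{-\sigma}$ and $s=(12/\rho)^\gamma=t^{1-\sigma}$. If $\rho>1/8$, the claim follows from $\varphi_t\leq8t$. Otherwise Lemmas \ref{net} and \ref{meas} show that, for every $x\in B_2$, the inequality $\varphi_t\leq u\leq2s$ holds on a fraction at least $\theta=cK^{-N}$ of the ball $B_{2\rho}(x)$.

Let $W(r)=\sup_{B_r}(\varphi_t-2s)^+$. The mean value inequality for $\varphi_t+t|\cdot-x|^2/2$ gives
$$W(r)\leq(1-\theta)\,W(r+2\rho)+2t\rho^2,\qquad r\leq2 .$$
We apply this $k=\lfloor1/(4\rho)\rfloor$ times, starting from $r=3/2$. Since $(1-\theta)^k\leq1/(k\theta)\leq8\rho/\theta$, we obtain
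$$W(3/2)\leq8t(1-\theta)^k+2t\rho^2/\theta\leq CK^Nt\rho .\qedhere$$
\end{proof}

Now we compare the operator $\pu$ with the Monge--Amp\`ere operator. The constant $\varepsilon_K$ comes from this lemma.

\begin{lemma}\label{cmp}
Let $A\in\sym$ satisfy $\pu(A)\leq0$, and let $-\mu$ be its smallest eigenvalue. Then $\mu\geq0$, and for $t>0$, $R>1$
$$\int_{[t,Rt]\cap[\mu,\infty)}\mdet(TI+A)\,\frac{dT}{T^{n+1}}\leq\frac1{\varepsilon_K}+CK^{n-2}\log R .$$
\end{lemma}

\begin{proof}
Clearly $\mu\geq0$. Let $T\geq\mu$. If $\lambda_2<0$, then two eigenvalues of $TI+A$ are at most $T$ and the remaining ones are at most $T+nKT$. Hence $\mdet(TI+A)\leq CK^{n-2}T^n$. If $\lambda_2\geq0$, then $\lambda_2+\dots+\lambda_n\leq K\mu$, and therefore
$$\mdet(TI+A)\leq(T-\mu)\Big(T+\frac{K\mu}{n-1}\Big)^{n-1}\leq(T-\mu)\Big(\frac{K\mu}{n-1}\Big)^{n-1}+CK^{n-2}T^n .$$
So the last bound holds in both cases. It remains to note that for $\mu>0$
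$$\int_\mu^\infty(T-\mu)\,\mu^{n-1}\,\frac{dT}{T^{n+1}}=\frac1{n(n-1)} .\qedhere$$
\end{proof}

\begin{theorem}\label{upper}
For every $\eta\in(0,1)$ there is $K_0(n,\eta)$ such that for $K\geq K_0$, $u\in\mathcal S_K$ and $\tau\geq1$
$$|\{u>\tau\}\cap B_1|\leq(1+\eta)\,\tau^{-(1-\eta)\varepsilon_K}\,|B_1| .$$
\end{theorem}

\begin{proof}
Fix $\zeta\in C_c^\infty(B_{3/2})$ with $\zeta\geq0$, $\zeta=1$ on $B_1$ and $\int\zeta\leq(1+\eta/2)|B_1|$. Put
$$C_t=\{\varphi_t=u\}\cap B_{3/2},\qquad V(t)=\int_{B_{3/2}\setminus C_t}\zeta .$$
The sets $C_t$ increase with $t$. Let $1\leq t\leq T$. By Proposition \ref{env}
$$\int\zeta\,\mdet(TI+H\varphi_T)=\int_{C_T}\zeta\,\mdet(TI+Hu),$$
$$\int\zeta\,\mdet(TI+H\varphi_t)\geq\int_{C_t}\zeta\,\mdet(TI+Hu)+(T-t)^nV(t).$$
We apply \eqref{cln} to $\varphi_T+T|x|^2/2$ and $\varphi_t+T|x|^2/2$. Both are bounded by $CT$ in $B_{3/2}$, and by Lemma \ref{small} they differ there by at most $CK^NT^{1-\sigma}$. Consequently
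$$\int_{C_T\setminus C_t}\zeta\,\mdet(TI+Hu)\geq(T-t)^nV(t)-CK^NT^{n-\sigma}.$$

Let $R=e^{\sqrt K}$ and $T\in[t,Rt]$. Up to a null set, $C_T\setminus C_t$ is contained in the part of $C_{Rt}\setminus C_t$ where $Hu\geq-TI$, and on that part the integrand is non negative. We enlarge the domain of integration accordingly, multiply by $T^{-n-1}$ and integrate over $[t,Rt]$. Fubini's theorem, Lemma \ref{cmp} and the inequality $(1-t/T)^n\geq1-nt/T$ give
$$\big(V(t)-V(Rt)\big)\Big(\frac1{\varepsilon_K}+CK^{n-3/2}\Big)\geq(\sqrt K-n)\,V(t)-CK^N\sqrt K\,t^{-\sigma}.$$
The second factor on the left equals $(1+O(K^{-1/2}))/\varepsilon_K$. Put $\varepsilon=(1-\eta)\varepsilon_K$. For large $K$ we obtain
$$V(Rt)\leq(1-\varepsilon\sqrt K)\,V(t)+CK^Nt^{-\sigma}\leq R^{-\varepsilon}V(t)+CK^Nt^{-\sigma}.$$

Define $t_0$ by $t_0^{-\sigma}=K^{-N-2}$, so that $\log t_0\leq CK\log K$, and let $t_j=R^jt_0$. Since $n\geq3$, for large $K$ we have $\varepsilon\leq\sigma/2$, and $(8Rt_0)^\varepsilon\to1$ as $K\to\infty$. Iterating the last inequality we get
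$$R^{j\varepsilon}V(t_j)\leq V(t_0)+CK^{-2}\sum_{i\geq0}R^{-i\sigma/2}\leq(1+\eta/2)|B_1|+CK^{-3/2}.$$
Suppose $8t_j\leq\tau<8t_{j+1}$. On $C_{t_j}$ we have $u=\varphi_{t_j}\leq8t_j\leq\tau$. Hence
$$|\{u>\tau\}\cap B_1|\leq V(t_j)\leq\big((1+\eta/2)|B_1|+CK^{-3/2}\big)(8Rt_0)^\varepsilon\,\tau^{-\varepsilon},$$
which gives the claim for large $K$. For $\tau<8t_0$ and large $K$ the asserted bound exceeds $|B_1|$, so there is nothing to prove.
\end{proof}

\section{Optimality of the exponent}

All cubes in this section are open, with sides parallel to the coordinate axes. We begin with a quantitative form of the usual lamination step. It matters that the perturbation is non negative and that the loss of scale is only polynomial.

\begin{lemma}\label{split}
There is $C_0=C_0(N)$ with the following property. Let $Q$ be a cube, $|\xi|=1$, $\alpha,\beta>0$, $\theta=\beta/(\alpha+\beta)$ and $0<\delta<\min\{\theta,1-\theta\}$. Divide $Q$ into $M^N$ equal cubes, where $M\geq C_0\delta^{-3}$. Then there is a non negative $\phi\in C_c^\infty(Q)$ such that
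$$H\phi\leq\alpha P_\xi+\delta(\alpha+\beta)I\qquad\text{in }Q.$$
Moreover there are two disjoint families of the small cubes, filling fractions at least $\theta-\delta$ and $1-\theta-\delta$ of $Q$, on which $H\phi\leq\alpha P_\xi$ and $H\phi=-\beta P_\xi$ respectively.
\end{lemma}

\begin{proof}
By scaling assume that $Q$ has side one. Mollifying a step function, we find a smooth $1$-periodic $f$ with mean zero and $-\beta\leq f\leq\alpha$, equal to $-\beta$ on an interval of length at least $1-\theta-\delta/8$. Let $F$ be the periodic function with $F''=f$ and $\min F=0$. Then $F,|F'|\leq\alpha+\beta$.

Take $\zeta\in C^\infty_c(Q)$ with $0\leq\zeta\leq1$, equal to one on a concentric cube $Q^*$ of volume $1-\delta/8$, with $|D\zeta|\leq C/\delta$ and $|D^2\zeta|\leq C/\delta^2$. Put
$$\phi(x)=d\,\zeta(x)\,\rho^2F(x\cdot\xi/\rho),\qquad\rho=c_0\delta^2 .$$
For $c_0=c_0(N)$ small, $H\phi$ differs from $\zeta f(x\cdot\xi/\rho)P_\xi$ by a matrix of norm at most $\delta(\alpha+\beta)$. On $Q^*$ the two are equal. This proves the first assertion.

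The small cubes contained in $Q^*$ fill a fraction at least $1-\delta/4$ of $Q$. On each small cube $x\cdot\xi/\rho$ varies by at most $\sqrt N/(M\rho)$, which is at most $\delta/8$ if $C_0$ is large. In one of the coordinate directions $f(x\cdot\xi/\rho)$ has period at most $\sqrt N\rho$. Hence the small cubes in $Q^*$ on which $f(x\cdot\xi/\rho)\equiv-\beta$ fill a fraction at least $1-\theta-5\delta/8-C\rho\geq1-\theta-\delta$. Choose among them a family filling a fraction between $1-\theta-\delta$ and $1-\theta$. The remaining small cubes in $Q^*$ form the other family.
\end{proof}

Let us fix the parameters. Let $\eta>0$ be small. Since $\prod_{j=1}^{n-2}(n-j)/j=n-1$, we can choose positive numbers $c_1,\dots,c_{n-1}$ with
$$c_{n-1}=1,\qquad jc_j>(n-j)c_{j+1}\quad(1\leq j\leq n-2),\qquad c_1<n-1+\eta .$$
Next choose $h\in(0,\eta)$ so small that
\begin{equation}\label{lyap}
(1-h)^j\sum_{i=0}^{n-1-j}\binom{n-j}{i}h^ic_{j+i}<c_j,\qquad1\leq j\leq n-2 .
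\end{equation}
This is possible because the left hand side equals $c_j+h\big((n-j)c_{j+1}-jc_j\big)+O(h^2)$. Put $L=1/(1-h)$ and define $y$ by
$$(n-1)(Ly+1)=(1-h)K .$$
With this choice, for any $b>0$ and $A\in\sym$,
\begin{equation}\label{adm}
\lambda_1\leq-(1-h)b\quad\text{and}\quad\lambda_n\leq(Ly+h)b\qquad\Longrightarrow\qquad\pu(A)\leq0 .
\end{equation}
From now on $K$, and with it $y$, is large in terms of $n$ and of the parameters already fixed. Finally let
$$\delta=y^{-n},\qquad M=\lceil C_0\delta^{-3}\rceil,\qquad k_0=\lceil\log^2y\rceil .$$

The next lemma removes one large positive eigenvalue from the Hessian on almost all of a cube.

\begin{lemma}\label{rep}
Let $Q$ be a cube of side $\ell$, let $b>0$, $|\xi|=1$, and let $u$ be a smooth function with $Hu\leq b\big((y+1)P_\xi-I\big)$ in $Q$. Then there is a non negative $\phi\in C_c^\infty(Q)$ such that $u+\phi$ is a supersolution in $Q$ and
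$$H(u+\phi)\leq-bI$$
on a finite family of disjoint cubes of side at least $\ell M^{-nk_0}$, filling a fraction at least $1-(n-1+\eta)y^{2-n}$ of $Q$.
\end{lemma}

\begin{proof}
We may assume $b=1$. Choose an orthonormal basis $e_1=\xi,e_2,\dots,e_n$ over $\ff$. We say that a cube has label $X\in\rr^n$ if the function constructed so far satisfies $Hu\leq\sum_iX_iP_{e_i}$ on it. Initially $Q$ has label $(y,-1,\dots,-1)$, and $u$ is a supersolution by \eqref{adm}.

We perform rounds $k=0,\dots,k_0-1$. A cube entering round $k$ has a label in $\{-L^k,yL^k\}^n$ with $J$ positive entries, where $1\leq J\leq n-2$. During the round each entry is treated once, first the positive ones and then the negative ones. To treat the entry $X_i$ we add the function from Lemma \ref{split} with
$$\xi=e_i,\qquad\alpha=yL^{k+1}-X_i,\qquad\beta=X_i+L^{k+1}.$$
On the two resulting families of cubes the $i$-th entry becomes $yL^{k+1}$ and $-L^{k+1}$ respectively, and the other entries do not change. The remaining small cubes are abandoned. Computing $\theta$, we find that, up to the error $\delta$,
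\begin{itemize}
\item a negative entry becomes positive on a fraction $h/(y+1)$ of the cube,
\item a positive entry becomes negative on a fraction $hy/(y+1)$ of the cube.
\end{itemize}
A cube is also abandoned as soon as its label has $n-1$ positive entries. If at the end of a round all entries are negative, the cube is declared successful and is not modified any more. Successful cubes satisfy the required inequality and have side at least $\ell M^{-nk_0}$.

We check that the function remains a supersolution. Whenever an entry is treated, the label has at least two negative entries. So some entry other than the treated one is at most $-L^k$. Also $\delta(\alpha+\beta)=\delta(y+1)L^{k+1}\leq hL^k$. Hence on the whole cube the new Hessian has $\lambda_1\leq-(1-h)L^k$ and $\lambda_n\leq(Ly+h)L^k$, and \eqref{adm} applies.

It remains to estimate the volume of the successful cubes. Consider the Markov chain on $\{0,\dots,n\}$, started at $1$, whose step is
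$$J'=\mathrm{Bin}\Big(J,\,1-\frac{hy}{y+1}\Big)+\mathrm{Bin}\Big(n-J,\,\frac h{y+1}\Big)$$
with independent binomial variables. We stop it when it reaches $0$ or a value at least $n-1$. Because the positive entries are treated first, the number of positive entries reaches $n-1$ during a round only if the completed round would end with $J'\geq n-1$. At most $nk_0$ entries are treated in succession, and each treatment introduces an error of at most $2\delta$. Thus the successful cubes fill a fraction at least
$$\mathbb P(\text{the chain stops at $0$ within $k_0$ steps})-2nk_0\delta .$$

Put $g(0)=0$, $g(n)=1$ and $g(j)=c_jy^{j+1-n}$ for $1\leq j\leq n-1$. For $1\leq j\leq n-2$, the quantity $y^{n-1-j}\,\mathbb E[g(J')\,|\,J=j]$ converges as $y\to\infty$ to the left hand side of \eqref{lyap}. Indeed, the outcomes in which some positive entry becomes negative, and the outcome $J'=n$, contribute $O(1/y)$. So for large $y$ the function $g$ of the stopped chain is a supermartingale. The probability of stopping at a value at least $n-1$ is therefore at most $g(1)=c_1y^{2-n}$.

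From each state the chain jumps to $0$ with probability at least $(h/4)^n$. Hence it is still running after $k_0$ steps with probability at most $(1-(h/4)^n)^{k_0}=o(y^{2-n})$. Since $nk_0\delta=o(y^{2-n})$ and $c_1<n-1+\eta$, the lemma follows.
\end{proof}

Now we combine this with a radial bump. Let $Q_0=(-\frac12,\frac12)^N$ and $\omega=|B_{1/2}|$. On a cube of side $\ell$ where $Hu\leq-bI$, the number $b\ell^2$ measures the size of the values of $u$. It is this number that has to grow.

\begin{lemma}\label{cycle}
There are a non negative $\Phi\in C_c^\infty(Q_0)$, finitely many disjoint cubes $Q_i\subset Q_0$ with sides $\ell_i$, and numbers $b_i>0$ such that:

(a) $\pu(H\Phi-I)\leq0$ in $Q_0$, and $H\Phi-I\leq-b_iI$ in $Q_i$;

(b) $\vartheta:=\sum_i|Q_i|\geq1-\omega(n-1+\eta)y^{2-n}$;

(c) the numbers $G_i=\log(b_i\ell_i^2)$ satisfy
$$|G_i|\leq Cy,\qquad\frac1\vartheta\sum_i|Q_i|\,G_i\geq(1-2\eta)\frac{\omega y}{n}.$$
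\end{lemma}

\begin{proof}
The mean of $\log(1/|x|)$ over $B_1$ is $1/N$. So we can fix, independently of $K$, a smooth function $g$ on $[0,\infty)$ with $0\leq-rg'(r)\leq1$, constant near $0$ and supported in $[0,1)$, such that the mean of $g(|x|)$ over $B_1$ is at least $(1-\eta)/N$. Put $Y=d(y-1)$, $r=2|x|$ and
$$w(x)=\frac14\int_r^\infty s\,\big(e^{Yg(s)}-1\big)\,ds .$$
Then $w\in C_c^\infty(B_{1/2})$, $w\geq0$, and by \eqref{rad}
$$Hw-I=e^{Yg(r)}\big(-I+(y-1)\,|rg'(r)|\,P_\nu\big).$$
By \eqref{adm} the function $w-|x|^2/2$ is a supersolution.

Divide $Q_0$ into $M^N$ equal cubes. Those which do not meet the support of $w$ are included in the family $(Q_i)$, with $b_i=1$. The others lie in $B_{1/2}$, so their total volume is at most $\omega$. Let $Q'$ be one of them, and let $r'$ and $\nu'$ be the values of $r$ and $\nu$ at its center (any unit vector will do if the center is $0$). The derivatives of $Hw$ are bounded by $Cy^2e^{Yg}$, and $M\geq y^{3n}$. Hence on $Q'$
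$$Hw-I\leq e^{Yg(r')}\big((y-1)P_{\nu'}-(1-1/y)I\big)\leq b'\big((y+1)P_{\nu'}-I\big),$$
where $b'=(1-1/y)e^{Yg(r')}$. We apply Lemma \ref{rep} in $Q'$ to $w-|x|^2/2$, and include the resulting cubes in the family, with $b_i=b'$. Let $\Phi$ be the sum of $w$ and of all the functions obtained in this way. Then (a) and (b) hold.

All the sides $\ell_i$ lie between $M^{-nk_0-1}$ and $1$. So for every $Q_i$ we have $G_i=Yg(r')+O(\log^3y)$, where $r'$ refers to the cube of the first subdivision containing $Q_i$. In particular $|G_i|\leq Cy$. Each cube of the first subdivision is filled by the $Q_i$ up to a fraction $o(1)$. Comparing a Riemann sum with the integral we get
$$\sum_i|Q_i|\,G_i=Y\int_{Q_0}g(2|x|)\,dx+o(y)\geq(1-\eta)\frac{\omega y}{n}+o(y).$$
As $\vartheta\leq1$, this proves (c).
\end{proof}

\begin{theorem}\label{lower}
For every $\eta\in(0,1)$ there is $K_0(n,\eta)$ such that for $K\geq K_0$ and every $\tau\geq1$ there is a smooth $u\in\mathcal S_K$ with
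$$|\{u>\tau\}\cap B_1|\geq(1-\eta)\,\tau^{-(1+\eta)\varepsilon_K}\,|B_1| .$$
\end{theorem}

\begin{proof}
It is enough to prove this for small $\eta$, with $C(n)\eta$ in place of $\eta$ in the conclusion. Start with $u_0=1-|x|^2/36$. It is non negative in $B_6$ and $Hu_0=-I/18$. Choose finitely many disjoint cubes, with closures in $B_1$, filling a fraction at least $1-\eta$ of $B_1$. We call them the cubes of generation zero and assign to them the level $b=1/18$.

Suppose that $Q$ is a cube of generation $j$, with center $x_Q$, side $\ell$ and level $b$, so that $Hu_j\leq-bI$ in $Q$. We put
$$u_{j+1}=u_j+b\ell^2\,\Phi\big((x-x_Q)/\ell\big)\qquad\text{in }Q,$$
and $u_{j+1}=u_j$ outside the cubes of generation $j$. The cubes $x_Q+\ell Q_i$, with levels $bb_i$, form generation $j+1$. By Lemma \ref{cycle}(a) and the monotonicity of $\pu$, every $u_j$ is a smooth non negative supersolution. It equals $u_0\leq1$ near $\partial B_1$, so $u_j\in\mathcal S_K$.

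The cubes of generation $j$ fill a fraction at least $(1-\eta)\vartheta^j$ of $B_1$. Equip their union with the normalized Lebesgue measure. Then $\log(b\ell^2)$ is the sum of a term bounded independently of $K$ and of $j$ independent random variables, each taking the value $G_i$ with probability $|Q_i|/\vartheta$. Put
$$G=(1-\eta)(1-2\eta)\frac{\omega y}{n}.$$
By Lemma \ref{cycle}(c) and Chebyshev's inequality there is $j_0$, independent of $K$, with the following property. For $j\geq j_0$ we have $b\ell^2\geq ce^{jG}$ on cubes making up a fraction at least $1-\eta$ of generation $j$.

On each such cube $u_j\geq0$ and $\Delta u_j\leq-Nb$. Comparison with the solution of $\Delta v=-Nb$ vanishing on the boundary of the cube gives $u_j\geq cb\ell^2$ on a fraction $1-\eta$ of the cube. Altogether, for $j\geq j_0$,
$$|\{u_j\geq ce^{jG}\}\cap B_1|\geq(1-\eta)^3\,\vartheta^j\,|B_1| ,$$
with $c>0$ independent of $j$ and $K$.

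Take $j=j_0+\lceil G^{-1}\log\tau\rceil$, where we may assume $j_0\geq1$. For large $K$ we have $ce^{G}>1$, so $ce^{jG}>\tau$. By Lemma \ref{cycle}(b), for large $K$,
$$\vartheta^{j_0+1}\geq1-\eta,\qquad-\log\vartheta\leq\omega(n-1+2\eta)\,y^{2-n}.$$
Therefore $\vartheta^j\geq(1-\eta)\tau^{-\varepsilon}$, where
$$\varepsilon=\frac{\omega(n-1+2\eta)\,y^{2-n}}{G}\leq(1+C(n)\eta)\,n(n-1)\,y^{1-n}.$$
Finally $h<\eta$ gives $y\geq(1-3\eta)K/(n-1)$ for large $K$. Hence $\varepsilon\leq(1+C(n)\eta)\varepsilon_K$, and $u=u_j$ has the required property.
\end{proof}

We can now answer the question from the Introduction. Let $p(K)$ be the supremum of those $p$ for which \eqref{wh} holds, with some constant, for all non negative supersolutions in $B_6\subset\ff^n$. For $\theta\in(0,1)$ let $m(\theta,K)$ be the best constant in the growth lemma. This is the infimum of $\inf_{B_1}u$ over all non negative supersolutions in $B_6$ with $|\{u\geq1\}\cap B_1|\geq\theta|B_1|$.

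\begin{theorem}\label{main}
For $\ff=\rr,\cc,\hh$, for $n\geq3$ and $\theta\in(0,1)$,
$$\lim_{K\to\infty}K^{n-1}p(K)=n(n-1)^n,\qquad\lim_{K\to\infty}\frac{\log m(\theta,K)}{K^{n-1}}=\frac{\log\theta}{n(n-1)^n}.$$
\end{theorem}

\begin{proof}
Fix $\eta\in(0,1-\theta)$ and let $K$ be large. We apply Theorem \ref{upper} to $u/s$, where $s>\inf_{B_1}u$, and integrate the distribution function. This gives \eqref{wh} for every $p<(1-\eta)\varepsilon_K$. The functions from Theorem \ref{lower} satisfy $\int_{B_1}u^p\geq c\,\tau^{p-(1+\eta)\varepsilon_K}$, which is unbounded in $\tau$ if $p>(1+\eta)\varepsilon_K$. This proves the first formula.

Suppose that $|\{u\geq1\}\cap B_1|\geq\theta|B_1|$ and $\inf_{B_1}u<s<1$. Theorem \ref{upper} for $u/s$, with $\tau\nearrow1/s$, gives $\theta\leq(1+\eta)s^{(1-\eta)\varepsilon_K}$. In the other direction, let $\tau$ solve $(1-\eta)\tau^{-(1+\eta)\varepsilon_K}=\theta$. Dividing the function from Theorem \ref{lower} by $\tau$ we see that $m(\theta,K)\leq1/\tau$. Thus
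$$\frac{1}{1-\eta}\log\frac\theta{1+\eta}\;\leq\;\varepsilon_K\log m(\theta,K)\;\leq\;\frac1{1+\eta}\log\frac\theta{1-\eta},$$
and we let $\eta\to0$.
\end{proof}

\begin{thebibliography}{CKNS85}
\bibitem[A03]{A03} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).
\bibitem[AV06]{AV06} S. Alesker, M. Verbitsky, \emph{Plurisubharmonic functions on hypercomplex manifolds and HKT-geometry}, J. Geom. Anal. 16 (2006).
\bibitem[ASS12]{ASS12} S. Armstrong, L. Silvestre, C. Smart, \emph{Partial regularity of solutions of fully nonlinear, uniformly elliptic equations}, Comm. Pure Appl. Math. 65 (2012).
\bibitem[BT76]{BT76} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).
\bibitem[CC95]{CC95} L. Caffarelli, X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, AMS Colloquium Publications 43, 1995.
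\bibitem[CKNS85]{CKNS85} L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985).
\bibitem[CNS84]{CNS84} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I}, Comm. Pure Appl. Math. 37 (1984).
\bibitem[CTW26]{CTW26} S. Chen, N. S. Trudinger, X.-J. Wang, \emph{Sharp maximum estimates for linear uniformly elliptic equations with measurable coefficients}, arXiv:2610.23596.
\bibitem[CFM05]{CFM05} S. Conti, D. Faraco, F. Maggi, \emph{A new approach to counterexamples to $L^1$ estimates}, Arch. Ration. Mech. Anal. 175 (2005).
\bibitem[DK14]{DK14} S. Dinew, S. Ko\l odziej, \emph{A priori estimates for complex Hessian equations}, Anal. PDE 7 (2014).
\bibitem[F03]{F03} D. Faraco, \emph{Milton's conjecture on the regularity of solutions to isotropic equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).
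\bibitem[HW26]{HW26} J.-Y. Hung, N. Wu, \emph{Sharp $L^q$ estimate of adjoint problem and Pucci conjecture}, arXiv:2610.19633.
\bibitem[K96]{K96} S. Ko\l odziej, \emph{Some sufficient conditions for solvability of the Dirichlet problem for the complex Monge--Amp\`ere operator}, Ann. Polon. Math. 65 (1996).
\bibitem[K98]{K98} S. Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem[KS80]{KS80} N. V. Krylov, M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
\bibitem[Le20]{Le20} N. Q. Le, \emph{Polynomial decay in $W^{2,\varepsilon}$ estimates for viscosity supersolutions of fully nonlinear elliptic equations}, Math. Res. Lett. 27 (2020).
\bibitem[Lin86]{Lin86} F.-H. Lin, \emph{Second derivative $L^p$-estimates for elliptic equations of nondivergent type}, Proc. Amer. Math. Soc. 96 (1986).
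\bibitem[M19]{M19} C. Mooney, \emph{A proof of the Krylov--Safonov theorem without localization}, Comm. Partial Differential Equations 44 (2019).
\bibitem[MS03]{MS03} S. M\"uller, V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003).
\bibitem[NT23]{NT23} T. M. Nascimento, E. V. Teixeira, \emph{New regularity estimates for fully nonlinear elliptic equations}, J. Math. Pures Appl. 171 (2023).
\bibitem[NT26]{NT26} T. M. Nascimento, E. V. Teixeira, \emph{Sharp Hessian integrability for fully nonlinear elliptic supersolutions in low dimensions}, arXiv:2609.06817.
\bibitem[Opt26]{Opt26} \emph{Optimal integrability of $m$-subharmonic functions, complex Hessian equations and applications}, arXiv:2612.11316.
\bibitem[S20]{S20} M. Sroka, \emph{Weak solutions to the quaternionic Monge--Amp\`ere equation}, Anal. PDE 13 (2020).
\bibitem[T80]{T80} N. S. Trudinger, \emph{Local estimates for subsolutions and supersolutions of general second order elliptic quasilinear equations}, Invent. Math. 61 (1980).
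\end{thebibliography}

\end{document}
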